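\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newenvironment{pf}[1][Proof]{\medskip\noindent{\bf #1:} }{$\diamond$\medskip}

\begin{document}

\title{Flows, Density and Rigidity for Real and Complex Kleinian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_1,\Gamma_2$ be cocompact groups of isometries of real hyperbolic space of dimension at least three, and let $h$ be a quasiconformal map of the boundary sphere which is not conformal. Biswas proved that the closure of $\langle\Gamma_1,h^{-1}\Gamma_2h\rangle$ contains a flow. We prove that it contains every smooth flow. Unless the sphere has dimension four, it therefore contains every orientation-preserving homeomorphism. The result holds for all lattices, and for all finitely generated subgroups of $PSL_2(\C)$ whose limit set is the sphere. For lattices of complex hyperbolic space the closure contains every smooth contact flow. For cocompact groups, quasiconformality can be replaced by the existence of a non-conformal differential at one point. As applications we obtain pattern rigidity for arbitrary patterns in real and complex hyperbolic space, and the quasiconformal case of a conjecture of Kwakkel and Tal on the maximality of the M\"obius group.
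\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The aim of this paper is to determine the closed group of homeomorphisms generated by a lattice and a non-conformal quasiconformal map $f$ of the boundary sphere. For cocompact lattices of real hyperbolic space, Biswas \cite{Bi} showed that this group contains a non-trivial one-parameter subgroup, and deduced both Mostow rigidity and pattern rigidity. We show that the group contains all diffeomorphisms isotopic to the identity. In particular, a lattice of $PSL_2(\C)$ and any one orientation-preserving quasiconformal map which is not M\"obius generate a dense subgroup of $\Homeo_+(S^2)$.

\subsection{Statement of results}

Mostow's proof of rigidity \cite{Mo} magnifies a boundary map at a point of differentiability until it becomes linear. The same device appears in the work of Sullivan \cite{Su} and McMullen \cite{Mc} on groups of infinite covolume, and in the pattern rigidity theorems of Schwartz \cite{Sc} and Biswas--Mj \cite{BM}. Biswas \cite{Bi} used it to produce a flow. His theorem is the closest earlier result, and we know of no later strengthening of it.

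A related question is which closed groups of homeomorphisms contain the whole conformal group. The conformal group is a maximal convergence group, by Gehring--Martin \cite{GM} in the real case and Basmajian--Zeinalian \cite{BZ} in the complex case. On the circle, Giblin--Markovic \cite{GiM} proved that the M\"obius group is a maximal closed subgroup of $\Homeo_+(S^1)$. Kwakkel--Tal \cite{KT} conjectured the same for $S^2$, and Lakatos--Tal \cite{LT} proved that a group of diffeomorphisms of $S^2$ properly containing the M\"obius group is $4$-transitive and has elements of positive entropy.

Throughout, $X$ is the hyperbolic space of dimension $n+1$ over $\K$, where either $\K=\R$ and $n\geq2$, or $\K=\C$ and $n\geq1$. Its boundary $S$ is the unit sphere of $\K^{n+1}$, and $\Homeo(S)$ has the uniform topology. We write $G$ for the isometry group of $X$ and $G^\circ$ for its identity component. Elements of $G$, regarded as maps of $S$, are called conformal. Let $\DD$ be the group of diffeomorphisms of $S$ smoothly isotopic to the identity if $\K=\R$, and the group of contactomorphisms contact isotopic to the identity if $\K=\C$. For subgroups $\Gamma_1,\Gamma_2$ of $G$ and $h\in\Homeo(S)$ put
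$$
\hat G=\overline{\langle\Gamma_1,\ h^{-1}\Gamma_2h\rangle}\subset\Homeo(S).
$$

A discrete group is of {\it divergence type} if almost every point of $S$ is a conical limit point. A closed subgroup of $G$ has {\it bounded injectivity radius} if there is an $R$ such that each point of $X$ is moved a distance at most $R$ by some non-elliptic element of the subgroup. Lattices have both properties, and $G^\circ$ has the second. A subgroup is {\it Zariski dense} if its real Zariski closure contains $G^\circ$. By a {\it differential} of $h$ we mean an invertible one, taken in the sense of Pansu when $\K=\C$ (see Definition \ref{differential}).

Our first result produces all conformal flows.

\begin{theorem}\label{conformal flows}
Let $\Gamma_1$ be discrete and Zariski dense, and let $\Gamma_2$ be closed with bounded injectivity radius. If $h\in\Homeo(S)$ has a non-conformal differential at some conical limit point of $\Gamma_1$, then $\hat G$ contains $G^\circ$.
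\end{theorem}

Zooming-in replaces $h$ by its differential $A$, and $\Gamma_2$ by a geometric limit $\Lambda$, as in \cite{Mc}. So $\hat G$ contains a conformal conjugate of $A^{-1}\Lambda A$. The new observation is that the point where $A$ is singular can be carried to every limit point of $\Gamma_1$. This gives uncountably many elements of $\hat G$ in one finite-dimensional family of rational maps. Some of them must accumulate, and a second zoom turns their differences into translations. The idea of obtaining flows by renormalising near-identity maps with a contraction goes back to Nakai \cite{Na} and Rebelo \cite{Re}, and is central in \cite{Bi}.

The second result produces all the other flows.

\begin{theorem}\label{all flows}
If $h\in\Homeo(S)$ has a non-conformal differential at some point, then $\overline{\langle G^\circ,h^{-1}G^\circ h\rangle}$ contains $\DD$.
\end{theorem}

Here we first find linear vector fields whose flows lie in the group. These fields are not smooth at infinity, but averaging over rotations yields polynomial fields on the sphere, and brackets then give all polynomial (contact) fields. In the real case the last step is a spherical analogue of Ogievetsky's theorem \cite{Og} that the affine and conformal fields generate all polynomial vector fields on flat space.

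Together these give our main theorem.

\begin{theorem}\label{main}
Let $\Gamma_1,\Gamma_2$ be discrete subgroups of $G$, at least one of which has bounded injectivity radius, and let $h\in\Homeo(S)$. Then $\hat G$ contains $\DD$ in each of the following cases.

\smallskip
\noindent (1) Both groups are of divergence type (for example lattices), and $h$ is quasiconformal but not conformal.

\smallskip
\noindent (2) Both groups are Zariski dense, and $h$ has a non-conformal differential at a point $x$ such that $x$ and $h(x)$ are conical limit points of $\Gamma_1$ and $\Gamma_2$ respectively.
\end{theorem}

The main theorem of \cite{Bi} is case (1) for $\K=\R$ and cocompact groups, with one flow in place of $\DD$. For cocompact groups every point is conical, so (2) asks only for one point of non-conformal differentiability. Taking $\Gamma_1=\Gamma_2=\Gamma$ shows that $\overline{\langle\Gamma,h\rangle}$ contains $\DD$. The conclusion is best possible, since $\hat G=\overline{\DD}$ when $\Gamma_1,\Gamma_2\subset G^\circ$ and $h\in\DD$.

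\begin{cor}\label{dense}
In Theorem \ref{main} let $\K=\R$. Then $\hat G$ contains every orientation-preserving diffeomorphism of $S^n$. If $n\neq4$, then $\hat G$ is equal to $\Homeo_+(S^n)$ or to $\Homeo(S^n)$.
\end{cor}

For finitely generated Kleinian groups in dimension three we get an exact criterion.

\begin{cor}\label{finitely generated}
For a finitely generated discrete group $\Gamma<PSL_2(\C)$ the following are equivalent.

\smallskip
\noindent (1) The limit set of $\Gamma$ is $S^2$.

\smallskip
\noindent (2) For every orientation-preserving quasiconformal map $f$ which is not M\"obius, $\langle\Gamma,f\rangle$ is dense in $\Homeo_+(S^2)$.
\end{cor}

Theorem \ref{all flows} also bears on the conjecture of Kwakkel and Tal.

\begin{cor}\label{maximal}
Let $H$ be a closed subgroup of $\Homeo(S)$ containing $G^\circ$. If $H$ contains a non-conformal quasiconformal map, or any map with a non-conformal differential at one point, then $H\supset\DD$. If moreover $\K=\R$ and $n\neq4$, then $H\supset\Homeo_+(S^n)$.
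\end{cor}

This proves the conjecture for every group containing, say, a non-M\"obius $C^1$ diffeomorphism. We do not prove it for groups with no regularity at all.

Finally, call a non-empty collection $\JJ$ of proper closed subsets of $S$ a {\it pattern} if it is a closed discrete subset of the space of compact sets with at least two points, in the Hausdorff topology. The standard example consists of the translates of the limit sets of finitely many infinite quasiconvex subgroups of infinite index in a cocompact lattice (see \cite{Mj}). The question of their rigidity was posed by Mosher--Sageev--Whyte \cite{MSW}.

\begin{cor}\label{pattern}
Let $\Gamma_1,\Gamma_2$ be discrete groups of divergence type, at least one with bounded injectivity radius, and let $\JJ_i$ be a $\Gamma_i$-invariant pattern. Every quasiconformal map $h$ with $h(\JJ_1)=\JJ_2$ is conformal. If the $\Gamma_i$ are lattices, then $\Gamma_1$ and $h^{-1}\Gamma_2h$ are commensurable.
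\end{cor}

For cocompact lattices with $\K=\R$ this is due to Biswas \cite{Bi}. For $\K=\C$ it was known for cyclic subgroups \cite{Sc} and for certain duality and Poincar\'e duality subgroups \cite{BM}; see \cite{Mj} for related results. On the boundaries of the quaternionic hyperbolic spaces and the Cayley plane every quasiconformal map is conformal \cite{Pa}. Pattern rigidity therefore holds for lattices of every rank one symmetric space other than the hyperbolic plane.

\section{Zooming-in: Differentials and Geometric Limits}

We fix coordinates in 2.1, and record two properties of conjugates by a linear map in 2.2. In 2.3 we show that $\hat G$ contains uncountably many such conjugates.

\subsection{Coordinates and differentials}

Write points of $S$ as $y=(y_0,y')\in\K\times\K^n$, and put $\infty=(1,0)$. The Cayley transform
\begin{equation}\label{cayley}
z=\frac{y'}{1-y_0},\qquad |z|^2-it=\frac{1+y_0}{1-y_0}
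\end{equation}
identifies $S-\{\infty\}$ with a group $N$ of pairs $(z,t)$. If $\K=\R$, then $t=0$ and $N=\R^n$. If $\K=\C$, then $N=\C^n\times\R$ is the Heisenberg group, with
$$
(z,t)(z',t')=\Big(z+z',\ t+t'+2\Im\sum z_j\bar z'_j\Big).
$$
In the complex case the contact structure is the kernel of $\theta=\Im\sum_{j=0}^n\bar y_j\,dy_j$. On $N$ it is the kernel of the left-invariant form
\begin{equation}\label{forms}
\theta_N=dt+2\Im\sum_{j=1}^n\bar z_j\,dz_j=\frac{2\,\theta}{|1-y_0|^2}.
\end{equation}

Put $\|(z,t)\|=(|z|^4+t^2)^{1/4}$. The left translations $\tau_p$ and the dilations $\delta_r(z,t)=(rz,r^2t)$ generate a subgroup $B$ of $G^\circ$ which is transitive on $X$. If $o$ is the centre of the ball, then $r\mapsto\delta_ro$ is the geodesic from $0$ to $\infty$.

By a {\it linear map} we mean an automorphism of $N$ commuting with the dilations, extended to $S$ by fixing $\infty$. It has the form $A(z,t)=(A_0z,ct)$, where $A_0$ is real linear and invertible and, if $\K=\C$, multiplies the symplectic form by $c$. Such a map normalises $B$ and preserves the contact structure on $N$. It is conformal exactly when $A_0$ is a Euclidean similarity. The stabiliser of $\infty$ in $G$ consists of the translations composed with the conformal linear maps. Every other element of $G$ has the form $s_1\iota s_2$, where $s_1,s_2\in G$ fix $\infty$ and $\iota$ is the inversion $y_0\mapsto-y_0$, that is,
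$$
\iota(z,t)=\Big(\frac{z}{|z|^2-it},\ \frac{-t}{|z|^4+t^2}\Big).
$$

\begin{lemma}\label{convergence}
Let $f_k,f\in\Homeo(S)$ with $f(\infty)=\infty$. If $f_k\to f$ uniformly on compact subsets of $N$, then $f_k\to f$ uniformly on $S$.
\end{lemma}

\begin{pf}
We may assume $f=\id$. Let $U\subset U'$ be the round balls about $\infty$ of small radii $\epsilon$ and $2\epsilon$. For large $k$ the connected set $S-U'$ misses $f_k(\partial U)$ and contains $f_k(0)$. It is therefore disjoint from $f_k(U)$, so $f_k(U)\subset U'$.
\end{pf}

\begin{defn}\label{differential}
A linear map $A$ is a {\bf differential} of $h\in\Homeo(S)$ at $x$ if there are $g_1,g_2\in G$ with $g_1(0)=x$, $g_2(0)=h(x)$, and
$$
\delta_r^{-1}g_2^{-1}hg_1\delta_r\to A\quad\text{in }\Homeo(S)\text{ as }r\to0.
$$
\end{defn}

In this case $A^{-1}$ is a differential of $h^{-1}$ at $h(x)$. By Lemma \ref{convergence}, an invertible derivative (for $\K=\R$) or Pansu derivative (for $\K=\C$) is a differential in this sense. We use the following classical facts about a quasiconformal map $h$ of $S$; see \cite{Mo} for $\K=\R$ and \cite{Pa,KR} for $\K=\C$.

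\smallskip
\noindent (Q1) Both $h$ and $h^{-1}$ preserve null sets, and $h$ has an invertible (Pansu) derivative almost everywhere.

\smallskip
\noindent (Q2) If this derivative is conformal almost everywhere, then $h\in G$.

\subsection{Conjugates by a linear map}

Fix a non-conformal linear map $A$. For $g,\lambda\in G$ put
$$
\phi_{g,\lambda}=gA^{-1}\lambda Ag^{-1}\in\Homeo(S).
$$
Outside the points $g(\infty)$ and $gA^{-1}\lambda^{-1}(\infty)$ this is a local diffeomorphism. There it depends smoothly on $(g,\lambda)$, and it is a contact map if $\K=\C$.

The first lemma says that $\phi_{g,\lambda}$ determines $g(\infty)$ up to finitely many choices.

\begin{lemma}\label{singular}
Let $\lambda$ be non-elliptic and $\phi=\phi_{g,\lambda}$. The set $\Sigma(\phi)$ of points at which $\phi$ is either fixed or not differentiable (in the ordinary sense) is finite and contains $g(\infty)$.
\end{lemma}

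\begin{pf}
The map $\phi$ is conjugate to $\lambda$, so it has at most two fixed points. It also has at most two points of non-differentiability. If $\lambda$ fixes $\infty$, then $\phi$ fixes $g(\infty)$.

Otherwise $A^{-1}\lambda$ is a local diffeomorphism at $\infty$, and it is enough to show that $A$ is not differentiable at $\infty$. The map $\iota A\iota$ preserves $\{t=0\}$, and acts there by
$$
z\mapsto\frac{|z|^2}{|A_0z|^2}A_0z.
$$
This is homogeneous of degree one. If it were differentiable at $0$ it would be a real linear map $L$. Every non-zero vector would then be an eigenvector of $A_0^{-1}L$, so $|A_0z|/|z|$ would be constant and $A$ would be conformal.
\end{pf}

The second lemma plays the part that Schwartz's scattering lemma \cite{Sc} plays in \cite{Bi}.

\begin{lemma}\label{finite set}
Let $\Pi\subset N$ be a set on which no non-zero real polynomial vanishes identically. There is a finite set $F\subset\Pi$ such that any two of the maps $\phi_{g,\lambda}$ which agree on $F$ are equal.
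\end{lemma}

\begin{pf}
Each $\phi_{g,\lambda}$ is a composition of a bounded number of affine maps of $N$ and copies of $\iota$. So there is a $d$, independent of $g$ and $\lambda$, for which we can find a polynomial map $P$ and a non-zero polynomial $Q$, of degrees at most $d$, with $\phi_{g,\lambda}=P/Q$ wherever $Q\neq0$.

The polynomials of degree at most $4d$ form a finite-dimensional space, so there is a finite $F\subset\Pi$ on which no non-zero one vanishes identically. If two of our maps, represented by $P/Q$ and $P'/Q'$, agree on $F$, then $QQ'(PQ'-P'Q)$ vanishes on $F$ and hence everywhere. The two maps then agree on a dense set.
\end{pf}

\subsection{Zooming-in at a conical limit point}

In this subsection $\Gamma_1,\Gamma_2,h$ are as in Theorem \ref{conformal flows}, and $A$ is a non-conformal differential of $h$ at a conical limit point $x$ of $\Gamma_1$.

Let $\CC$ be the closure of the set of conjugates of $\Gamma_2$ in the Chabauty space of closed subgroups of $G$. It is compact, metrisable and invariant under conjugation. Recall that $\Lambda_k\to\Lambda$ means that $\Lambda$ is both the set of limits and the set of accumulation points of sequences $\lambda_k\in\Lambda_k$.

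\begin{lemma}\label{non-elliptic}
Every countable $\Lambda\in\CC$ contains a non-elliptic element.
\end{lemma}

\begin{pf}
Each conjugate of $\Gamma_2$ has a non-elliptic element moving $o$ at most $R$. Given $T\geq0$, some power of this element moves $o$ a distance in $[T,T+R]$. The existence of an element with displacement in $[T,T+R]$ passes to Chabauty limits, so $\Lambda$ is infinite. Being closed and countable, it is discrete.

Suppose all its elements are elliptic, and hence of finite order. By Schur's theorem on linear torsion groups, every finitely generated subgroup is finite, so it has a non-empty totally geodesic fixed set in $X$. Such a fixed set of least dimension is fixed pointwise by all of $\Lambda$. Then $\Lambda$ is finite, a contradiction.
\end{pf}

Now define
$$
E=\{g\in G:\ gA^{-1}\Lambda Ag^{-1}\subset\hat G\text{ for some }\Lambda\in\CC\}.
$$

\begin{prop}\label{limit set}
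The set $E(\infty)=\{g(\infty):g\in E\}$ contains the limit set of $\Gamma_1$.
\end{prop}

\begin{pf}
We first show that $E$ is not empty. Take $g_1,g_2$ as in Definition \ref{differential}. The ray $g_1\delta_ro$ tends to the conical point $x$ as $r\to0$. So there are $r_k\to0$ and $\gamma_k\in\Gamma_1$ such that $b_k=\gamma_kg_1\delta_{r_k}$ converges to some $g\in G$. Put
$$
h_k=\delta_{r_k}^{-1}g_2^{-1}hg_1\delta_{r_k},\qquad
\Lambda_k=\delta_{r_k}^{-1}g_2^{-1}\Gamma_2g_2\delta_{r_k}.
$$
Then $h_k\to A$, and along a subsequence $\Lambda_k\to\Lambda\in\CC$. Since
$$
b_kh_k^{-1}\Lambda_kh_kb_k^{-1}=\gamma_kh^{-1}\Gamma_2h\gamma_k^{-1}\subset\hat G,
$$
we get $gA^{-1}\Lambda Ag^{-1}\subset\hat G$ in the limit. Thus $g\in E$.

The set $E$ is closed, because $\hat G$ is closed and $\CC$ is compact. Clearly $\Gamma_1E=E$. Also $EB=E$. Indeed, for $b\in B$ the element $b'=AbA^{-1}$ lies in $B$, and
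$$
(gb)A^{-1}(b'^{-1}\Lambda b')A(gb)^{-1}=gA^{-1}\Lambda Ag^{-1}.
$$
Let $K$ be the stabiliser of $o$ in $G$. We have $G=KB$, and $B$ fixes $\infty$, so $E(\infty)=(E\cap K)(\infty)$. Hence $E(\infty)$ is non-empty, compact and $\Gamma_1$-invariant. As $\Gamma_1$ is non-elementary, every such set contains its limit set.
\end{pf}

\begin{prop}\label{uncountable}
The set $\Phi=\hat G\cap\{\phi_{g,\lambda}:g,\lambda\in G\}$ is uncountable.
\end{prop}

\begin{pf}
Suppose $\Phi$ is countable. Let $g\in E$, with associated group $\Lambda$. The map $\lambda\mapsto\phi_{g,\lambda}$ injects $\Lambda$ into $\Phi$, so $\Lambda$ is countable. By Lemmas \ref{non-elliptic} and \ref{singular}, $g(\infty)\in\Sigma(\phi)$ for some $\phi\in\Phi$ with $\Sigma(\phi)$ finite. Hence $E(\infty)$ is countable. But it contains the limit set of a non-elementary group, which is uncountable.
\end{pf}

\section{Generating flows}

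\subsection{Conformal flows}

\begin{prop}\label{translation}
Let $H$ be a closed subgroup of $\Homeo(S)$ containing a loxodromic element $\gamma\in G$, and let $x$ be a fixed point of $\gamma$. Suppose that $\psi_k\in H$ are smooth on a fixed neighbourhood of $x$, are contact there if $\K=\C$, and converge there to the identity in $C^2$. If $\psi_k(x)\neq x$ for all $k$, then $H\cap G$ is not discrete.
\end{prop}

\begin{pf}
After conjugating, and inverting $\gamma$ if necessary, we have $x=0$ and $\gamma=\delta_\rho m$. Here $0<\rho<1$, and $m$ lies in the compact group of linear maps preserving $\|\cdot\|$. Put $p_k=\psi_k(0)$, so that $0\neq p_k\to0$. Choose integers $j_k\to\infty$ such that $r_k=\rho^{j_k}$ satisfies $\rho<\|p_k\|/r_k\leq1$.

The maps $\chi_k=\tau_{p_k}^{-1}\psi_k$ fix $0$ and tend to the identity in $C^2$ near $0$. We claim that $\delta_{r_k}^{-1}\chi_k\delta_{r_k}\to\id$ uniformly on compact subsets of $N$. Write $\chi_k=(Z_k,T_k)$. The $C^1$ convergence gives
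$$
Z_k(r_kz,r_k^2t)=r_kz+o(r_k),
$$
which proves the claim if $\K=\R$. If $\K=\C$, the contact plane at $0$ is $\{t=0\}$, so the first derivatives of $T_k$ in the $z$ directions vanish at $0$. Also $\partial_tT_k(0)\to1$, and the second derivatives of $T_k$ tend to zero uniformly near $0$. Taylor's formula gives
$$
T_k(r_kz,r_k^2t)=r_k^2t+o(r_k^2),
$$
and the claim follows.

Put $q_k=\delta_{r_k}^{-1}(p_k)$, so that $\rho<\|q_k\|\leq1$. Then
$$
\gamma^{-j_k}\psi_k\gamma^{j_k}=m^{-j_k}\,\tau_{q_k}\,(\delta_{r_k}^{-1}\chi_k\delta_{r_k})\,m^{j_k}.
$$
Along a subsequence $q_k$ and $m^{j_k}$ converge. These elements of $H$ then converge to a non-trivial translation $\tau$, uniformly on $S$ by Lemma \ref{convergence}. So $\tau\in H$, and the non-trivial translations $\gamma^j\tau\gamma^{-j}\in H\cap G$ tend to the identity as $j\to+\infty$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{conformal flows}]
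Choose a parameter $(g,\lambda)$ for each element of the uncountable set $\Phi$. An uncountable subset of $G\times G$ contains one of its accumulation points. So there are $\phi=\phi_{g,\lambda}\in\Phi$ and $\phi_k=\phi_{g_k,\lambda_k}\in\Phi$ with $\phi_k\neq\phi$ and $(g_k,\lambda_k)\to(g,\lambda)$. The maps $\psi_k=\phi^{-1}\phi_k\in\hat G$ converge smoothly to the identity on compact subsets of
$$
U=S-\{g(\infty),\,gA^{-1}\lambda^{-1}(\infty)\}.
$$

Let $\Pi$ be the set of points of $U\cap N$ fixed by some loxodromic element of $\Gamma_1$. It contains all but finitely many points of a $\Gamma_1$-orbit. The action of $G^\circ$ on $S$ is algebraic and transitive, and $\Gamma_1$ is Zariski dense, so no non-zero polynomial vanishes on $\Pi$. Let $F\subset\Pi$ be given by Lemma \ref{finite set}. Each $\psi_k$ moves a point of $F$, so along a subsequence they all move the same point. By Proposition \ref{translation}, the closed subgroup $\hat G\cap G$ of $G$ is not discrete.

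Its Lie algebra is non-zero and invariant under $\Gamma_1$. By Zariski density it is an ideal in the simple Lie algebra of $G$. Hence $\hat G\supset G^\circ$.
\end{pf}

\subsection{The vector fields of a closed group}

Let $H$ be a closed subgroup of $\Homeo(S)$. Regard $S$ as a submanifold of $\K^{n+1}$. Let $\LL$ be the set of continuous tangent vector fields $Y$ on $S$ for which there are $f_s\in H$, $s>0$, with
$$
f_s=\id+sY+o(s)\quad\text{uniformly on $S$ as }s\to0.
$$
We do not ask that $f_s$ depend continuously on $s$. Part (2) of the next lemma is Euler's method, used for affine fields in \cite{Bi}.

\begin{lemma}\label{tangent}
(1) $\LL$ is a linear space, closed under uniform limits and invariant under every diffeomorphism in $H$.

\smallskip
\noindent (2) If $Y\in\LL$ is smooth, then its flow $e^{sY}$ lies in $H$.

\smallskip
\noindent (3) The smooth fields in $\LL$ form a Lie algebra.
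\end{lemma}

\begin{pf}
(1) Suppose $f_s,f'_s$ represent $Y,Y'$. By uniform continuity of the fields, $f_sf'_s$ represents $Y+Y'$, $f_s^{-1}$ represents $-Y$, and $f_{cs}$ represents $cY$ for $c>0$. For a diffeomorphism $g\in H$, the family $gf_sg^{-1}$ represents $g_*Y$.

Suppose $Y_j\to Y$ uniformly, where $Y_j$ is represented by $f_{j,s}$. Choose $s_j$ strictly decreasing to $0$ with $|f_{j,s}-\id-sY_j|\leq s/j$ for $s\leq s_j$. Setting $f_s=f_{j,s}$ for $s_{j+1}<s\leq s_j$ gives a family representing $Y$.

(2) The uniform distance between $f_s$ and $e^{sY}$ is $o(s)$, and $e^{sY}$ has Lipschitz constant at most $e^{Cs}$ in the spherical metric. For fixed $s>0$, a telescoping sum bounds the distance between $(f_{s/k})^k$ and $e^{sY}$ by $ke^{Cs}o(s/k)$. This tends to $0$ as $k\to\infty$.

(3) By (1) and (2), the fields $s^{-1}(Y'-(e^{sY})_*Y')$ lie in $\LL$. They converge uniformly to $[Y,Y']$.
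\end{pf}

Let $\mathfrak s=\mathfrak{sl}_n(\R)$ if $\K=\R$, and $\mathfrak s=\mathfrak{sp}_{2n}(\R)$ if $\K=\C$. We identify $b\in\mathfrak s$ with the vector field on $N$ generating the flow of linear maps $(z,t)\mapsto(e^{sb}z,t)$.

\begin{lemma}\label{linear fields}
Suppose $H$ contains $G^\circ$ and $A^{-1}G^\circ A$, where $A$ is a non-conformal linear map. Then each field in $\mathfrak s$, extended by zero at $\infty$, belongs to $\LL$.
\end{lemma}

\begin{pf}
Let $M$ be $SO(n)$ or $U(n)$ respectively, with Lie algebra $\mathfrak m$. It is a subgroup of $G^\circ$. The intersection of $H$ with $SL_n(\R)$, respectively $Sp_{2n}(\R)$, is a closed subgroup containing $M$ and $A_0^{-1}MA_0$. These two groups are different. For otherwise $|A_0z|^2$ would be $M$-invariant, hence a multiple of $|z|^2$. Since $\mathfrak s/\mathfrak m$ is an irreducible real representation of $M$, the Lie algebra of the intersection is $\mathfrak s$. So the flows of $\mathfrak s$ lie in $H$.

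Next we check that the fields are continuous on $S$. With $w=|z|^2-it$, the inverse of \eqref{cayley} is $y_0=(w-1)/(w+1)$, $y'=2z/(w+1)$. Along one of our flows $\dot z=O(|w|^{1/2})$ and $\dot w=O(|w|)$. Hence $\dot y=O(|w|^{-1/2})$, which tends to zero at $\infty$.

Finally, a flow $f_s$ with continuous generator $Y$ satisfies $f_s-\id=\int_0^sY\circ f_\sigma\,d\sigma=sY+o(s)$ uniformly.
\end{pf}

\subsection{Polynomial vector fields}

\begin{prop}\label{real}
Let $\K=\R$. If $H\supset G^\circ$ and $\LL\supset\mathfrak s$, then $\LL$ contains every smooth vector field on $S$.
\end{prop}

\begin{pf}
Identify $u\in\R^{n+1}$ with the linear function $y\mapsto\langle u,y\rangle$, and let $\partial_u=u-\langle u,y\rangle y$ be its gradient on $S$. The fields $\partial_u$ and $u\partial_v-v\partial_u$ are conformal, so they lie in $\LL$.

\medskip
\noindent{\it Step 1: $u\partial_v\in\LL$ for all $u,v$.} Let $W$ be the space of gradients of quadratic forms on $S$. It is an absolutely irreducible representation of $O(n+1)$, isomorphic to the space of traceless quadratic forms. Its restriction to $O(n)$ is $\mathrm{Sym}^2\R^n\oplus\R^n$, which contains $\R^n$ once, because $-I$ acts trivially on the first summand. By Frobenius reciprocity, $W$ occurs exactly once in the space of $L^2$ vector fields. So the orthogonal projection onto $W$ is given by integrating over $O(n+1)$ against a multiple of the character of $W$.

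Let $\LL_0$ be the uniformly closed span of the $O(n+1)$-translates of $\mathfrak s$. The reflection $y_1\mapsto-y_1$ preserves $\mathfrak s$, so translates by $SO(n+1)$ suffice, and $\LL_0\subset\LL$. The projection onto $W$ maps $\LL_0$ into itself.

Consider $Y=z_1\,\partial/\partial z_2\in\mathfrak s$. The spherical measure is $d\sigma=2^n(1+|z|^2)^{-n}dz$, and $1-y_0=2/(1+|z|^2)$. Therefore
$$
\operatorname{div}_\sigma Y=-\frac{2nz_1z_2}{1+|z|^2}=-\frac{n\,y_1y_2}{1-y_0}.
$$
Since $Y$ is bounded on $S$, integration by parts gives no boundary term at $\infty$, and
$$
\int_S\langle Y,\nabla(y_1y_2)\rangle\,d\sigma=n\int_S\frac{y_1^2y_2^2}{1-y_0}\,d\sigma>0.
$$
So $\LL_0\cap W\neq0$, and $W\subset\LL_0$ by irreducibility. In particular $u\partial_v+v\partial_u=\nabla(uv)\in\LL$, which completes Step 1.

\medskip
\noindent{\it Step 2: $P\partial_v\in\LL$ for all polynomials $P$ and all $v$.} Assume this for degrees at most $d$, where $d\geq1$. Let $P$ be homogeneous of degree $d$, and let $D_uP$ be its directional derivative in $\R^{n+1}$. By Euler's identity,
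$$
[\partial_u,P\partial_u]=(D_uP)\,\partial_u-d\,uP\,\partial_u.
$$
Hence $uP\partial_u\in\LL$, and polarising gives $P(u\partial_v+v\partial_u)\in\LL$.

Now fix $Q$ homogeneous of degree $d-1$. The class of $Q\,a\,u\,\partial_v$ modulo $\LL$ is trilinear in $(a,u,v)$. It is symmetric in $(a,u)$, and we have just shown that it is skew in $(u,v)$. A trilinear map with these symmetries is zero. This gives the statement in degree $d+1$.

\medskip
Every tangent field $Y=(Y_0,\dots,Y_n)$ equals $\sum Y_j\partial_{e_j}$, where $(e_j)$ is the standard basis. The Proposition follows from the Weierstrass approximation theorem.
\end{pf}

\subsection{Polynomial contact fields}

Let $\K=\C$. For a smooth real function $F$ on $S$, let $Y_F$ be the unique contact field with $\theta(Y_F)=F$. The map $F\mapsto Y_F$ is continuous from $C^1$ to $C^0$. Extend functions to $\C^{n+1}-\{0\}$ so as to be homogeneous of degree two. The bracket of contact fields then corresponds, up to a non-zero constant, to the Poisson bracket $\sum_j(\partial_jF\,\bar\partial_jF'-\bar\partial_jF\,\partial_jF')$. We write $\{F,F'\}$ for the resulting complex bilinear bracket of functions on $S$.

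A polynomial $P$ of bidegree $(a,b)$ in $(y,\bar y)$ has homogeneous extension $|y|^{2-a-b}P$. The Poisson bracket of $|y|^2$ with $P$ is $(b-a)P$. If $P'$ has bidegree $(c,d)$, the Leibniz rule therefore gives, on $S$,
\begin{equation}\label{bracket}
\{P,P'\}=\sum_{j=0}^n\big(\partial_jP\,\bar\partial_jP'-\bar\partial_jP\,\partial_jP'\big)+\big((b-1)(c-1)-(a-1)(d-1)\big)PP'.
\end{equation}

Let $\HH^{p,q}$ be the space of restrictions to $S$ of harmonic polynomials of bidegree $(p,q)$. These are pairwise inequivalent irreducible representations of $U(n+1)$, and their sum is the space of all polynomial functions on $S$ \cite[Chapter 12]{Ru}. Note that $e_{p,q}=y_0^p\bar y_1^q$ lies in $\HH^{p,q}$.

\begin{prop}\label{complex}
Let $\K=\C$. If $H\supset G^\circ$ and $\LL\supset\mathfrak s$, then $\LL$ contains every smooth contact vector field on $S$.
\end{prop}

\begin{pf}
Let $\mathfrak h$ be the space of smooth complex functions $F$ with $Y_{\Re F},Y_{\Im F}\in\LL$. By Lemma \ref{tangent} it is a $U(n+1)$-invariant complex Lie algebra, closed under conjugation and under $C^1$ limits of smooth functions. Integrating against characters shows that $\mathfrak h\supset\HH^{p,q}$ as soon as some element of $\mathfrak h$ is not orthogonal to $\HH^{p,q}$. The conformal fields $y\mapsto iy$ and $y\mapsto u-\langle y,u\rangle y$ have Hamiltonians $1$ and $2\Im\langle u,y\rangle$. So $\mathfrak h$ contains $\HH^{0,0}$, $\HH^{1,0}$ and $\HH^{0,1}$.

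\medskip
\noindent{\it Step 1: $\HH^{2,0}\subset\mathfrak h$.} Let $Y\in\mathfrak s$ be the field $\dot z=(i\bar z_1,0,\dots,0)$, $\dot t=0$. It is a contact field on $N$, with $\theta_N(Y)=2\Re z_1^2$. By \eqref{cayley} and \eqref{forms},
$$
\theta(Y)=\Re\Big(y_1^2\,\frac{1-\bar y_0}{1-y_0}\Big).
$$
Average $Y$ over the rotations $y_0\mapsto e^{is}y_0$ to get a continuous field $Y'\in\LL$. On the dense open set $\{|y_0|<1\}$ the field $Y'$ is smooth and contact. Expanding $1/(1-y_0)$ as a geometric series shows that its Hamiltonian there is the polynomial
$$
F=(1-|y_0|^2)\Re y_1^2.
$$
By continuity $Y'=Y_F$ on all of $S$, so $F\in\mathfrak h$. Step 1 follows, since $y_1^2\in\HH^{2,0}$ and
$$
\int_SF\,\bar y_1^2\,d\sigma=\frac12\int_S(1-|y_0|^2)|y_1|^4\,d\sigma>0.
$$

\medskip
\noindent{\it Step 2: $\HH^{p,q}\subset\mathfrak h$ for all $p,q$.} Formula \eqref{bracket} gives
\begin{align*}
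\{e_{p,0},e_{1,0}\}&=(p-1)\,e_{p+1,0},\\
\{e_{p,0},e_{0,q}\}&=\big(1-(p-1)(q-1)\big)\,e_{p,q},\\
\{e_{3,2},\bar y_0\}&=(3-|y_0|^2)\,e_{2,2}.
\end{align*}
By Step 1 and the first identity, $\mathfrak h$ contains every $\HH^{p,0}$, and hence by conjugation every $\HH^{0,q}$. The coefficient in the second identity vanishes only for $(p,q)=(0,0)$ and $(2,2)$. So $\mathfrak h$ contains every $\HH^{p,q}$ except possibly $\HH^{2,2}$. The third identity then gives an element of $\mathfrak h$ whose inner product with $e_{2,2}$ is positive.

\medskip
Polynomials are $C^1$-dense in the smooth functions, so the proof is complete.
\end{pf}

\subsection{Existence of all flows}

\begin{pf}[Proof of Theorem \ref{all flows}]
Let $H=\overline{\langle G^\circ,h^{-1}G^\circ h\rangle}$, and take $g_1,g_2,A$ as in Definition \ref{differential}, with $A$ non-conformal. The group $G$ normalises both $G^\circ$ and $\DD$. Replacing $h$ by $g_2^{-1}hg_1$, and so $H$ by $g_1^{-1}Hg_1$, we may assume that $h_r=\delta_r^{-1}h\delta_r\to A$. As $\delta_r\in G^\circ$, we have
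$$
h_r^{-1}G^\circ h_r=\delta_r^{-1}h^{-1}G^\circ h\delta_r\subset H.
$$
Hence $A^{-1}G^\circ A\subset H$.

By Lemma \ref{linear fields} and Propositions \ref{real} and \ref{complex}, $\LL$ contains every smooth field if $\K=\R$, and every smooth contact field if $\K=\C$. By Lemma \ref{tangent} their flows lie in $H$. An element of $\DD$ is the time-one map of a smooth time-dependent field $Y_s$ of the same kind. It is the uniform limit of the products
$$
e^{Y_{(k-1)/k}/k}\circ\cdots\circ e^{Y_{1/k}/k}\circ e^{Y_0/k}\in H,
$$
and so it belongs to $H$.
\end{pf}

\section{Applications}

\subsection{Kleinian groups and quasiconformal maps}

\begin{pf}[Proof of Theorem \ref{main}]
We first reduce (1) to (2). A group of divergence type has limit set $S$. It therefore fixes no point of $X\cup S$ and preserves no proper totally geodesic submanifold. A closed subgroup of $G$ with these two properties is discrete or contains $G^\circ$ \cite{ChG}. Applying this to the Zariski closure shows that each $\Gamma_i$ is Zariski dense. By (Q1) and (Q2), $h$ has a non-conformal differential on a set of positive measure. By (Q1), for almost every $x$ the points $x$ and $h(x)$ are conical for $\Gamma_1$ and $\Gamma_2$ respectively. So (2) holds.

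Now assume (2). We claim that $\hat G$ contains both $G^\circ$ and $h^{-1}G^\circ h$. This claim is unchanged when $(\Gamma_1,\Gamma_2,h)$ is replaced by $(\Gamma_2,\Gamma_1,h^{-1})$, which replaces $\hat G$ by $h\hat Gh^{-1}$. So we may assume that $\Gamma_2$ has bounded injectivity radius. Theorem \ref{conformal flows} gives $G^\circ\subset\hat G$.

The closed group $h\hat Gh^{-1}$ now contains $\Gamma_2$ and $hG^\circ h^{-1}$. The map $h^{-1}$ has a non-conformal differential at $h(x)$, a conical limit point of $\Gamma_2$. Theorem \ref{conformal flows}, applied to the triple $(\Gamma_2,G^\circ,h^{-1})$, gives $G^\circ\subset h\hat Gh^{-1}$. This proves the claim, and Theorem \ref{all flows} finishes the proof.
\end{pf}

\subsection{Dense subgroups}

\begin{lemma}\label{closure}
Let $\K=\R$. Then $\overline\DD$ contains every orientation-preserving diffeomorphism of $S^n$, and $\overline\DD=\Homeo_+(S^n)$ if $n\neq4$.
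\end{lemma}

\begin{pf}
Let $f$ be an orientation-preserving diffeomorphism. After composing with an element of $\DD$, we may assume that $f$ is the identity near $\infty$. Then $\delta_rf^{-1}\delta_r^{-1}\to\id$ as $r\to0$. So $f$ is the limit of the maps $(f\delta_rf^{-1})\delta_r^{-1}$, which lie in $\DD$.

For $n\leq3$, every homeomorphism of $S^n$ is a uniform limit of diffeomorphisms \cite{Mun}. For $n\geq5$ this is true of every homeomorphism isotopic to the identity \cite{Mu}, and every orientation-preserving homeomorphism of $S^n$ is isotopic to the identity by Kirby's stable homeomorphism theorem \cite{Ki}.
\end{pf}

Corollary \ref{dense} follows from this Lemma and Theorem \ref{main}. Corollary \ref{maximal} follows from the Lemma, Theorem \ref{all flows}, (Q1) and (Q2).

\begin{pf}[Proof of Corollary \ref{finitely generated}]
Assume (1). By Selberg's lemma we may pass to a torsion-free subgroup of finite index, which has the same limit set. The quotient $3$-manifold is tame \cite{Ag,CG}. A tame hyperbolic $3$-manifold with limit set $S^2$ has ergodic geodesic flow \cite{Ca}, so $\Gamma$ is of divergence type. When the fundamental group is finitely generated, the radius of an embedded ball in the convex core is bounded above \cite{Bo}. Here the convex core is the whole manifold, so $\Gamma$ has bounded injectivity radius. Now (2) follows from Corollary \ref{dense} with $\Gamma_1=\Gamma_2=\Gamma$ and $h=f$.

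If (1) fails, choose a small open disc $U$ in the domain of discontinuity with pairwise disjoint translates. Let $f\neq\id$ be a diffeomorphism supported in $U$. It is quasiconformal and not M\"obius. The group $\langle\Gamma,f\rangle$ preserves the non-empty proper closed set $S^2-\Gamma U$, so it is not dense.
\end{pf}

\subsection{Pattern rigidity}

The deduction from Theorem \ref{main} follows the one in \cite{Bi}.

\begin{pf}[Proof of Corollary \ref{pattern}]
Let $H$ be the group of homeomorphisms of $S$ preserving $\JJ_1$. If $f_k\to f$ in $\Homeo(S)$ and $J\in\JJ_1$, then $f_k^{\pm1}(J)\to f^{\pm1}(J)$, and the limits have at least two points. As $\JJ_1$ is closed, $H$ is closed. It contains $\Gamma_1$ and $h^{-1}\Gamma_2h$, and hence $\hat G$.

On the other hand $H$ does not contain $G^\circ$. Otherwise the connected group $G^\circ$ would fix each member of the discrete set $\JJ_1$, which is impossible since $G^\circ$ is transitive on $S$. So $h$ is conformal by Theorem \ref{main}.

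The Lie algebra of $H\cap G$ is proper and invariant under the Zariski dense group $\Gamma_1$, so it is zero. Thus $H\cap G$ is a discrete group containing $\Gamma_1$ and $h^{-1}\Gamma_2h$. If these are lattices, both have finite index in it.
\end{pf}

\begin{thebibliography}{MSW}

\bibitem[Ag]{Ag} I. Agol, {\it Tameness of hyperbolic 3-manifolds}, arXiv:math/0405568.

\bibitem[BZ]{BZ} A. Basmajian and M. Zeinalian, {\it Maximal convergence groups and rank one symmetric spaces}, arXiv:math/0410500.

\bibitem[Bi]{Bi} K. Biswas, {\it Flows, fixed points and rigidity for Kleinian groups}, Geom. Funct. Anal. 22 (2012); arXiv:0903.2419.

\bibitem[BM]{BM} K. Biswas and M. Mj, {\it Pattern rigidity in hyperbolic spaces: duality and PD subgroups}, Groups Geom. Dyn. 6 (2012); arXiv:0809.4449.

\bibitem[Bo]{Bo} B. H. Bowditch, {\it An upper bound for injectivity radii in convex cores}, Groups Geom. Dyn. 7 (2013), 109--126.

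\bibitem[CG]{CG} D. Calegari and D. Gabai, {\it Shrinkwrapping and the taming of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem[Ca]{Ca} R. D. Canary, {\it Ends of hyperbolic 3-manifolds}, J. Amer. Math. Soc. 6 (1993).

\bibitem[ChG]{ChG} S. S. Chen and L. Greenberg, {\it Hyperbolic spaces}, in Contributions to Analysis, Academic Press, 1974.

\bibitem[GM]{GM} F. W. Gehring and G. J. Martin, {\it Discrete quasiconformal groups I}, Proc. London Math. Soc. 55 (1987).

\bibitem[GiM]{GiM} J. Giblin and V. Markovic, {\it Classification of continuously transitive circle groups}, Geom. Topol. 10 (2006).

\bibitem[Ki]{Ki} R. C. Kirby, {\it Stable homeomorphisms and the annulus conjecture}, Ann. of Math. 89 (1969).

\bibitem[KR]{KR} A. Kor\'anyi and H. M. Reimann, {\it Foundations for the theory of quasiconformal mappings on the Heisenberg group}, Adv. Math. 111 (1995).

\bibitem[KT]{KT} F. Kwakkel and F. A. Tal, {\it Homogeneous transformation groups of the sphere}, arXiv:1309.0179.

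\bibitem[LT]{LT} U. Lakatos and F. A. Tal, {\it On proper extensions of the conformal group of sphere diffeomorphisms}, arXiv:2112.14694.

\bibitem[Mc]{Mc} C. T. McMullen, {\it Renormalization and 3-manifolds which fiber over the circle}, Ann. of Math. Studies 142, Princeton, 1996.

\bibitem[Mj]{Mj} M. Mj, {\it Pattern rigidity and the Hilbert--Smith conjecture}, Geom. Topol. 16 (2012); arXiv:0906.4243.

\bibitem[MSW]{MSW} L. Mosher, M. Sageev and K. Whyte, {\it Quasi-actions on trees II: finite depth Bass--Serre trees}, Mem. Amer. Math. Soc. 214 (2011).

\bibitem[Mo]{Mo} G. D. Mostow, {\it Quasi-conformal mappings in $n$-space and the rigidity of hyperbolic space forms}, Publ. Math. IH\'ES 34 (1968).

\bibitem[Mu]{Mu} S. M\"uller, {\it Uniform approximation of homeomorphisms by diffeomorphisms}, Topology Appl. 178 (2014); arXiv:0901.1002.

\bibitem[Mun]{Mun} J. Munkres, {\it Obstructions to the smoothing of piecewise-differentiable homeomorphisms}, Ann. of Math. 72 (1960).

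\bibitem[Na]{Na} I. Nakai, {\it Separatrices for non solvable dynamics on $\C,0$}, Ann. Inst. Fourier 44 (1994).

\bibitem[Og]{Og} V. I. Ogievetsky, {\it Infinite-dimensional algebra of general covariance group as the closure of finite-dimensional algebras of conformal and linear groups}, Lett. Nuovo Cimento 8 (1973).

\bibitem[Pa]{Pa} P. Pansu, {\it M\'etriques de Carnot--Carath\'eodory et quasiisom\'etries des espaces sym\'etriques de rang un}, Ann. of Math. 129 (1989).

\bibitem[Re]{Re} J. C. Rebelo, {\it Ergodicity and rigidity for certain subgroups of $\mathrm{Diff}^\omega(S^1)$}, Ann. Sci. \'Ecole Norm. Sup. 32 (1999).

\bibitem[Ru]{Ru} W. Rudin, {\it Function theory in the unit ball of $\C^n$}, Springer, 1980.

\bibitem[Sc]{Sc} R. E. Schwartz, {\it Symmetric patterns of geodesics and automorphisms of surface groups}, Invent. Math. 128 (1997).

\bibitem[Su]{Su} D. Sullivan, {\it On the ergodic theory at infinity of an arbitrary discrete group of hyperbolic motions}, in Riemann Surfaces and Related Topics, Ann. of Math. Studies 97, Princeton, 1981.

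\end{thebibliography}

\end{document}
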